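# Absolute purity for p-adic étale Tate twists, and the Gersten complex for K₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove purity for the syntomic complexes $\mathbb Z/p^r(n)$ along every closed immersion of regular noetherian schemes, in every weight and in the optimal range of degrees. There is no hypothesis on ramification or on the fibres in characteristic $p$. We deduce cycle class maps on all regular schemes. For every regular local ring $A$, we also deduce that the Gersten complex for $K_2$ is exact at the divisor term and that $CH^3(A)=0$.

## 1. Introduction

Fix a prime $p$ and $r\ge1$. Let $T(n)=\mathbb Z/p^r(n)$ be the syntomic complexes of [BMS, BL]. They equal $\mu_{p^r}^{\otimes n}$ where $p$ is invertible, $W_r\Omega^n_{\log}[-n]$ on regular $\mathbb F_p$-schemes, and Sato's $p$-adic étale Tate twists on semistable arithmetic schemes [BM].

Let $i:Z\to X$ be a closed immersion of regular noetherian schemes, of pure codimension $c$. The purity axiom of the Beilinson–Lichtenbaum programme predicts that $Ri^!T(n)_X$ agrees with $T(n-c)_Z[-2c]$ in degrees $\le n+c$. For $Z$ of characteristic $p$ this is Sato's axiom T3 [Sa, §1.1].

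### Previous results

- If $p$ is invertible, purity holds in all degrees. This is Gabber's theorem [Fuj].
- In characteristic $p$, it is due to Milne and Gros for smooth varieties [Gr], and to Shiho for regular schemes [Sh].
- In mixed characteristic, Sato [Sa] proved T3 when $X$ has smooth or semistable reduction over a Dedekind ring with perfect residue fields at $p$. See also [Ge] for the smooth case.
- For arbitrary regular $X$ and weights $n\le1$, there are the purity theorems for the Brauer group [Če] and for flat cohomology [ČS].
- For arbitrary regular $p$-torsion-free $X$, all $n$, and $Z$ of characteristic $p$, Bhatt–Mathew [BM, Theorem 1.8] gives $R^qi^!T(n)=0$ for $q\le n$. This bound does not improve with $c$.
- Tang [Ta1, Ta2] constructed Gysin maps for regular immersions in great generality.

To my knowledge, purity for general regular schemes of mixed characteristic was open.

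### New results

**Theorem A.** Let $i:Z\to X$ be a closed immersion of regular noetherian schemes, of pure codimension $c$, and let $n\ge0$. There is a Gysin map
$$\mathrm{Gys}:T(n-c)_Z[-2c]\longrightarrow Ri^!T(n)_X$$
whose cone lies in degrees $\ge n+c+1$. If $\mathcal O_Z$ is $p$-torsion-free, the cone lies in degrees $\ge n+c+2$.

In particular $H^{q-2c}(Z,T(n-c))\to H^q_Z(X,T(n))$ is bijective for $q\le n+c$. If $Z$ has characteristic $p$, then
$$W_r\Omega^{n-c}_{Z,\log}[-n-c]\;\simeq\;\tau_{\le n+c}Ri^!T(n)_X .$$

The range cannot be enlarged in general. Take $n=0$, $r=1$, $c\geq 1$, and let $Z$ be the origin of $\mathbb A^c_{\mathbb F_p}$. The source of Gys is zero, while $H^{c+1}_Z(X,\mathbb Z/p)=H^c_Z(X,\mathcal O)/(\mathrm{Frob}-1)\ne0$.

Write $X^{(a)}$ for the set of points of codimension $a$, and put
$$CH^a(X)=\operatorname{coker}\Big(\bigoplus_{X^{(a-1)}}k(x)^\times\xrightarrow{\rm div}\bigoplus_{X^{(a)}}\mathbb Z\Big).$$

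**Theorem B.** Let $X$ be regular and noetherian, and let $Y\subset X$ be closed of codimension $\ge a$.

1. For $n\geq0$, we have $H^q_Y(X,T(n))=0$ when $q<\min(2a,\,n+a+1)$.
2. $H^{2a}_Y(X,T(a))$ is free over $\mathbb Z/p^r$ on canonical classes $\mathrm{cl}(V)$, one for each component $V$ of $Y$ of codimension $a$.
3. These classes define a homomorphism $CH^a(X)\to H^{2a}(X,T(a))$.

**Theorem C.** Let $A$ be any regular local ring, with fraction field $K$ and spectrum $X$.

1. The following sequence, in which $\partial$ is the tame symbol, is exact:
$$K_2(K)\xrightarrow{\ \partial\ }\bigoplus_{X^{(1)}}k(x)^\times\xrightarrow{\rm div}\bigoplus_{X^{(2)}}\mathbb Z\longrightarrow0 .\tag{1}$$
2. $CH^3(A)=0$.
3. The map $H^3(A,T(2))\to H^3(K,T(2))$ is injective. Its image consists of the classes that extend over every height-one localization of $A$.

Parts 1 and 2 were known for rings containing a field [Q, Pa], for rings essentially smooth over a discrete valuation ring [Bl, GL], and for unramified rings [Sk]. See [KR] for related results on regular schemes over a discrete valuation ring. Surjectivity of div in (1) is classical; the new point is exactness in the middle. Part 2 is the codimension-three case of the Claborn–Fossum conjecture.

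A recent preprint of Li [Li, Theorem 3.1] proves that $0\to K_2(A)\to K_2(K)\to\bigoplus_{X^{(1)}} k(x)^\times$ is exact for every regular local ring. Theorem C supplies the remaining position. Together they give a flasque resolution of the sheaf $\mathcal K_2$, and hence:

**Corollary D (using [Li]).** Gersten's conjecture for $K_2$ holds for all regular local rings. Bloch's formula $CH^2(X)\cong H^2_{\rm Zar}(X,\mathcal K_2)$ holds for all regular noetherian schemes.

Nothing else here depends on [Li]. In contrast with Corollary D, Gersten injectivity for ramified rings fails with finite coefficients [Fe], and an integral counterexample for $K_3$ has been announced [O].

### Method and credit

Our use of a deformation space is in the spirit of Kresch [Kr]. To compare two specializations, he places both in one deformation space. He extends the relevant symmetry to the total space, and uses constructions that commute with base change, so that equivariance is automatic.

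We work with the deformation of $X$ to the normal bundle of $Z$. Our symmetries are scaling and the prismatic Frobenius. After adjoining all $p$-power roots of the deformation parameter $t$, both act on the cohomology of the total space, with Frobenius covering $t\mapsto t^p$. Equivariance then gives the prismatic local cohomology of $X$ a filtration by "pole order", which Frobenius multiplies by $p$. Order zero gives the Gysin term. In positive order Frobenius dominates, and a depth estimate on the total space finishes the proof.

Section 5 follows [Kr]: the cycle map is defined on cycles and on rational equivalences, compatibly with the boundary. Theorem C(1) says that Kresch's tame-symbol relations locally generate all relations among rational equivalences of codimension-two cycles.

The use of $v_1$, of relatively perfect base change and of $F$-smoothness comes from [BM]. Constructing Gysin maps from the equivariant cohomology of the deformation space is due to Tang [Ta1]. Formula (2) below is modelled on the key formula of [ČS]. Separating Frobenius from the canonical map by a filtration is a familiar device in topological cyclic homology; see [AMMN].

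## 2. Results used

Complexes are cohomologically graded and lie in derived ∞-categories. For a complex $C$, we write $C/f$ for the cone of $f$. The subcategory $D^{\ge e}$ is closed under limits, extensions, summands and filtered colimits. All schemes are quasi-compact and quasi-separated. For a functor $F$ and a closed subset $V\subset Y$, put $F_V(Y)=\operatorname{fib}(F(Y)\to F(Y\setminus V))$.

For a ring $B$, let $\Delta_B\{i\}$ be its twisted absolute prismatic cohomology. It has the Nygaard filtration $\mathcal N^{\ge\bullet}$ and the complete filtration by powers of the prismatic ideal $I$. The first quotient of the latter is $\overline\Delta_B\{i\}$. The divided Frobenius $\varphi$ maps $\mathcal N^{\ge j}\Delta_B\{i\}$ to $I^{j-i}\Delta_B\{i\}$. On graded pieces it induces a $B$-linear map $\mathcal N^j\Delta_B\to\overline\Delta_B\{j\}$, independent of $i$. Let $C^j(B)$ be the fibre of this map.

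**(I1)** [BL, §8.4]. The $T(n)$, $n\in\mathbb Z$, form a graded algebra of étale sheaves and commute with filtered colimits of rings. We have $T(0)=\mathbb Z/p^r$ and $T(1)=\operatorname{fib}(p^r:\mathbb G_m\to\mathbb G_m)$. The fibre of $T(n)(B)\to T(n)(B[1/p])$ is unchanged when $B$ is replaced by its derived $p$-completion $\hat B$. Moreover
$$T(n)(\hat B)=\operatorname{fib}\big(\varphi-\mathrm{can}:\mathcal N^{\ge n}\Delta_B\{n\}/p^r\to\Delta_B\{n\}/p^r\big).$$

**(I2)** [BM, §2.2 and §5]. There is a class $v_1\in H^0(\mathbb Z,\mathbb Z/p(p-1))$ such that inverting $v_1$ in $\bigoplus_i\mathbb Z/p(i)(B)$ gives $\bigoplus_iR\Gamma(B[1/p],\mu_p^{\otimes i})$. Modulo $p$, this class generates $I$ up to a twist. That is, the cone of $v_1:\Delta_B\{i\}/p\to\Delta_B\{i+p-1\}/p$ is $\overline\Delta_B\{i+p-1\}/p$.

**(I3)** [BL, §4.7 and Remark 5.5.8]. As functors to $B$-modules, $\overline\Delta_B\{i\}/p$ and $\mathcal N^i\Delta_B/p$ are built from the functors $L\Omega^j_{B/\mathbb Z}/p$ by shifts, extensions and sequential colimits. This follows from their descriptions as fibres of the Sen operator on the conjugate-filtered diffracted Hodge complex. In particular they commute with localization of $B$.

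**(I4)** [BM, §4.1 and Theorem 4.15]. Regular rings, and filtered colimits of regular rings, are $F$-smooth. This means that the Nygaard filtration on each $\Delta_B\{i\}$ is complete, and that
$$C^j(B)\otimes^L_BQ\in D^{\ge j+2}$$
for all $j\ge0$ and every $B$-module $Q$ killed by $p$.

**(I5)** [BL, Theorem 9.1.1]. The projective bundle formula holds for $T(*)$.

**(I6)** [Fuj]. Suppose $p$ is invertible and $Z=V(x_1,\dots,x_c)\subset X$ is a regular pair of codimension $c$. Then the class $e(x_1)\cdots e(x_c)$ induces $\mu_p^{\otimes(n-c)}[-2c]\simeq Ri^!\mu_p^{\otimes n}$.

Here, for a section $f$ of a line bundle on $Y$, we write $e(f)\in H^2_{V(f)}(Y,T(1))$ for its localized first Chern class. A unit $u$ has a Kummer class $(u)\in H^1(Y,T(1))$. For a function $f$, the class $e(f)$ is, up to a universal sign, the boundary of $(f)\in H^1(Y\setminus V(f),T(1))$.

## 3. Weights on prismatic cohomology

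In this section $r=1$, and $n\ge0$ is fixed. Put
$$T^\eta(Y)=R\Gamma(Y[1/p],\mu_p^{\otimes n}),\qquad S(Y)=\operatorname{fib}\big(T(n)(Y)\to T^\eta(Y)\big).$$
Let $M^i=\mathcal N^{\ge i}\Delta\{i\}/p$ and $P^i=\Delta\{i\}/p$. With colimits taken along $v_1$, define
$$M=\operatorname{fib}\big(M^n\to\operatorname*{colim}_mM^{n+m(p-1)}\big),\qquad P=\operatorname{fib}\big(P^n\to\operatorname*{colim}_mP^{n+m(p-1)}\big).$$
The maps $\varphi$ and can are multiplicative and agree on $v_1$. So (I1) and (I2) give a natural equivalence
$$S\simeq\operatorname{fib}(\varphi-\mathrm{can}:M\to P).\tag{2}$$

### Markings

A *marking* of a ring $B$ is a ring map $\mathbb Z[\Sigma]\to B$, where $\Sigma$ is a commutative monoid on which $\sigma\mapsto\sigma^p$ is bijective.

Each $\sigma$ has a Teichmüller lift $[\sigma]$ in every prism over $\mathbb Z[\Sigma]$. It satisfies $\varphi[\sigma]=[\sigma]^p$, because it has all $p$-power roots [BS, Lemma 2.32]. Thus $\Delta_B$ is a $\mathbb Z[\Sigma]$-algebra, naturally in the marked ring. The element $[\sigma]$ acts on $\overline\Delta_B\{i\}$ as $\sigma\in B$. It acts on $\mathcal N^j\Delta_B$ as $\sigma^p\in B$, since the identification $\mathcal N^0\Delta_B=\hat B$ is induced by $\varphi$.

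Consider functors $F$ that assign to each marked ring $(\Sigma,B)$ a complex of $\mathbb F_p[\Sigma]$-modules. Write $F'$ for $F$ with its module structure restricted along $\sigma\mapsto\sigma^p$. Then we have linear maps
$$\mathrm{can}:M\to P,\qquad \varphi:M\to P'.$$

Let $\Omega^j(B)=L\Omega^j_{B/\mathbb Z}/p$, with $\Sigma$ acting through $B$. Let $\mathcal C$ be the smallest class of functors that contains all $\Omega^j$ and $(\Omega^j)'$ and is closed under shifts, extensions and colimits.

Functors in $\mathcal C$ satisfy Zariski descent, so they extend to marked schemes. The formation of $F_V(Y)$ commutes with colimits in $F$, since it is computed by a finite limit.

**Lemma 3.1.** $M$ and $P$ belong to $\mathcal C$.

*Proof.* $P$ is a sequential colimit of finite extensions of the fibres of $v_1:P^i\to P^{i+p-1}$, for $i\ge n$. The same holds for $M$. The fibres for $P$ lie in $\mathcal C$ by (I2) and (I3). The cone of $\mathrm{can}:M^i\to P^i$ is a finite extension of the $\mathcal N^j\Delta/p$ with $0\le j<i$, so it lies in $\mathcal C$. Hence the fibres for $M$ lie in $\mathcal C$ too. ∎

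**Lemma 3.2.** Let $F\in\mathcal C$, let $\Sigma\to\Sigma_1$ be a map of monoids as above, and suppose $B_1=B\otimes^L_{\mathbb Z[\Sigma]}\mathbb Z[\Sigma_1]$ is an ordinary ring. Then
$$F(B)\otimes^L_{\mathbb F_p[\Sigma]}\mathbb F_p[\Sigma_1]\simeq F(B_1).$$

*Proof.* The ring $\mathbb F_p[\Sigma]$ is perfect, so $L_{\mathbb Z[\Sigma]/\mathbb Z}/p=0$. Hence $\Omega^j(B)=L\Omega^j_{B/\mathbb Z[\Sigma]}/p$, which commutes with base change. The same follows for $(\Omega^j)'$, because Frobenius is an automorphism of both monoid algebras. The assertion is stable under shifts, extensions and colimits. ∎

### Equivariance

Put
$$\Gamma=\mathbb Z[1/p],\quad G=\operatorname{Spec}\mathbb Z[\Gamma],\quad \mathbf A=\operatorname{Spec}\mathbb Z[t^{1/p^\infty}],\quad\Lambda=\mathbb F_p[t^{1/p^\infty}].$$
Thus $G$ is the inverse limit of $\mathbb G_m$ along the $p$-th power map. It acts on $\mathbf A$, with $t$ of weight 1. For any functor $F$ and any $G$-scheme $Y$, use the bar construction to define
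$$F^G(Y)=\operatorname{Tot}F(Y\times G^\bullet).$$

Suppose $Y\to\mathbf A$ is equivariant and $F\in\mathcal C$. The simplicial maps of $\mathbf A\times G^\bullet$ come from maps of monoids. By Lemma 3.2, $F(Y\times G^\bullet)$ is therefore a descent datum. It defines a quasi-coherent complex on $[\mathbf A/G]_{\mathbb F_p}$, that is, a complex of $\Gamma$-graded $\Lambda$-modules
$$F(Y)=\bigoplus_{w\in\Gamma}F(Y)_w .$$
The construction has the following properties, also with invariant supports.

- $F^G(Y)\to F(Y)$ is the inclusion of $F(Y)_0$.
- On $\Omega^j(Y)$ the grading is the usual grading of differential forms.
- $F'(Y)_w=F(Y)_{pw}$. So can preserves weights and $\varphi$ multiplies them by $p$.

## 4. Proof of Theorem A

### 4.1. The Gysin map

Let $J$ be the ideal of $Z$. Let $D=\operatorname{Spec}_X\bigoplus_{k\in\mathbb Z}J^kt^{-k}$ be the deformation to the normal bundle $N$, where $J^k=\mathcal O_X$ for $k\le0$. Put
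$$\tilde D=D\times_{\mathbb A^1}\mathbf A,\qquad\tilde Z=Z\times\mathbf A\subset\tilde D.$$
The group $G$ acts on this pair. The fibre where all $t^w=1$ is $(X,Z)$. The fibre where $t^w=0$ for all $w>0$ is $(N,Z)$.

Let $\bar N$ be the projective completion of $N$, with hyperplane $H$ at infinity and $\xi=c_1(\mathcal O(1))$. Define
$$\rho:T(n)_Z(N)=T(n)_Z(\bar N)\to T(n)(\bar N)\to T(n-c)(Z)[-2c],$$
where the last map takes the coefficient of $\xi^c$.

Put $W(n)=T(n)^G_{\tilde Z}(\tilde D)$. Forgetting equivariance and restricting to the two fibres gives
$$T(n-c)(Z)[-2c]\xleftarrow{\ \rho\, s_0\ }W(n)\xrightarrow{\ s_1\ }T(n)_Z(X).$$

**Proposition 4.1.**

(a) $\rho s_0$ is an equivalence.

(b) The cone of $s_1$ lies in $D^{\ge e}$, where $e=n+c+1$. If $\mathcal O_Z$ is $p$-torsion-free, we may take $e=n+c+2$.

These constructions are étale sheaves on $X$. So the proposition proves Theorem A, with $\mathrm{Gys}=s_1(\rho s_0)^{-1}$.

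**Reductions.** By dévissage and Zariski descent we may assume that $r=1$, that $X=\operatorname{Spec}A$, and that $J=(x_1,\dots,x_c)$. Then $D=\operatorname{Spec}R$ and $\tilde D=\operatorname{Spec}\tilde R$, where
$$R=A[t,y_1,\dots,y_c]/(ty_k-x_k)_k,\qquad\tilde R=R\otimes_{\mathbb Z[t]}\mathbb Z[t^{1/p^\infty}].$$
The $y_k$ have weight $-1$ and cut out $\tilde Z$. The relations $ty_k-x_k$ have weight 0 and form a Koszul-regular sequence.

Each ring $R[t^{1/p^m}]$ is regular. Indeed, $t^{1/p^m}$ is a nonzerodivisor with regular quotient $(A/J)[y]$, and inverting it gives a Laurent polynomial ring over $A$. So (I4) applies to $\tilde R$ and its localizations.

By (I5), the coefficient of $\xi^c$ identifies the fibre of $T(n)(\bar N)\to T(n)(H)$ with $T(n-c)(Z)[-2c]$. So (a) follows if the three maps
$$F^G_{\tilde Z}(\tilde D)\to F^G_Z(N),\qquad F^G(\bar N)\to F(\bar N),\qquad F^G(\bar N\setminus Z)\to F(H)\tag{3}$$
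are equivalences for $F=T(n)$. It suffices to prove this statement, and (b), separately for $T^\eta$ and for $S$.

### 4.2. The functor $T^\eta$

The cohomology of $Y[1/p]\times\mathbb G_m$ is free over that of $Y[1/p]$, on $1$ and the Kummer class of the coordinate. The $p$-th power map kills the Kummer class. Hence $T^\eta(Y\times G)=T^\eta(Y)$, and $(T^\eta)^G=T^\eta$.

The second map in (3) is therefore an equivalence. So is the third, because $\bar N\setminus Z$ is a line bundle over $H$.

Now apply (I6) to $V(y)=Z\times\mathbb A^1$ inside $\operatorname{Spec}R[t^{1/p^m}]$, and to the two fibres, with $p$ inverted. The class $\prod e(y_k)$ restricts to the corresponding class on each fibre. By homotopy invariance, both restriction maps on cohomology with supports are equivalences. Passing to the colimit over $m$ shows that the first map in (3), and $s_1$, are equivalences for $T^\eta$.

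### 4.3. Small weights

**Lemma 4.2.** Let $F\in\mathcal C$.

(i) The maps (3) are equivalences.

(ii) For $0\le w<1/p$, the map $t^w:F_{\tilde Z}(\tilde D)_0\to F_{\tilde Z}(\tilde D)_w$ is an equivalence.

*Proof.* Both assertions are stable under shifts, extensions and colimits. Passing from $\Omega^j$ to $(\Omega^j)'$ divides weights by $p$. So it suffices to treat $F=\Omega^j$, proving (ii) for $0\le w<1$.

Let
$$E=R\Gamma_{(y)}\big(L\Omega^j_{R/\mathbb Z[t]}\big)/p.$$
This is a complex of $\mathbb Z$-graded $\mathbb F_p[t]$-modules. As in Lemma 3.2,
$$\Omega^j_{\tilde Z}(\tilde D)=E\otimes_{\mathbb F_p[t]}\Lambda,\qquad\Omega^j_Z(N)=E/t.$$
The ring $\Lambda$ is free over $\mathbb F_p[t]$ on the $t^w$ with $0\le w<1$. So the weight-$w$ part of the first complex is $E_{\lfloor w\rfloor}$. This proves (ii).

For the first map in (3), it remains to show that $E_{-1}=0$. The complex $R\Gamma_{(y)}A[t,y]$ is concentrated in degree $c$. It has the $A$-basis $t^ky_1^{-\nu_1}\cdots y_c^{-\nu_c}$, with $k\ge0$ and all $\nu_l\ge1$. Its weights are therefore $\ge c$. By the Koszul resolution of $R$, the same holds for $R\Gamma_{(y)}R$.

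There are triangles
$$L_{A/\mathbb Z}\otimes^L_AR\to L_{R/\mathbb Z[t]}\to L_{R/A[t]},\qquad\bigoplus_kR\,dy_k\to L_{R/A[t]}\to R^c[1],$$
where the generators of $R^c$ have weight 0. So $L\Omega^j_{R/\mathbb Z[t]}$ is a finite extension of complexes
$$V\otimes_A^LR\;dy_{k_1}\wedge\dots\wedge dy_{k_s},\qquad s\le c,$$
with $V\in D(A)$ of weight 0. The local cohomology of such a complex has weights $\ge c-s\ge0$. Hence $E_{-1}=0$.

For the other two maps in (3), the Künneth formula reduces us to $Z=\operatorname{Spec}\mathbb Z$. The Hodge cohomology of $\mathbb P^c$ is spanned by powers of the hyperplane class, so it has weight 0. On the line bundle $\bar N\setminus Z\to H$, a local fibre coordinate and its differential have weight 1. So the forms of weight 0 are exactly the forms on $H$. ∎

By (2) and Lemma 3.1, the maps (3) are equivalences for $S$. This proves Proposition 4.1(a).

### 4.4. A depth estimate on the total space

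From now on, abbreviate $M_{\tilde Z}(\tilde D)$ and $P_{\tilde Z}(\tilde D)$ to $\mathsf M$ and $\mathsf P$. Put
$$\Phi=\operatorname{fib}(\varphi:\mathsf M\to \mathsf P').$$
This is a complex of graded $\Lambda$-modules, with $\Phi_w=\operatorname{fib}(\varphi:\mathsf M_w\to\mathsf P_{pw})$.

**Lemma 4.3.** $\Phi/t^a\in D^{\ge e}$ for every $a\in\Gamma_{>0}$.

*Proof.* We may forget the grading. Let $\Phi^i$ be the fibre of $\varphi:M^i\to(P^i)'$, evaluated on $\tilde D$ with supports in $\tilde Z$. Then
$$\Phi=\operatorname{fib}\big(\Phi^n\to\operatorname*{colim}_m\Phi^{n+m(p-1)}\big).$$
So it suffices to show that $\Phi^i/t^a\in D^{\ge e}$ for $i\ge n$.

Filter the source of $\varphi$ by the Nygaard filtration and the target by powers of $I$. Both filtrations are complete on $\tilde R$ and its localizations, by (I4). So $\Phi^i$ has a complete descending filtration by $\Lambda$-modules, with graded pieces
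$$R\Gamma_{(y)}\big(C^j(\tilde R)/p\big),\qquad j\ge i.$$
On these pieces $t^a\in\Lambda$ acts as $t^{pa}\in\tilde R$. The graded pieces of $\Phi^i/t^a$ are therefore
$$C^j(\tilde R)\otimes^L_{\tilde R}\Big(R\Gamma_{(y)}(\tilde R/t^{pa})\big/p\Big).\tag{4}$$

The module $\tilde R/t^{pa}$ is a finite extension of modules
$$\tilde R/t^b=(A/J)[y][t^{1/p^\infty}]/(t^b),\qquad0<b\le1.$$
Each of these is free over $(A/J)[y]$. Hence $R\Gamma_{(y)}(\tilde R/t^{pa})=Q[-c]$ for a module $Q$, and $Q$ is $p$-torsion-free if $A/J$ is.

The second factor of (4) thus has cohomology $Q[p]$ in degree $c-1$ and $Q/pQ$ in degree $c$. By (I4), the complex (4) lies in $D^{\ge j+c+1}$. It lies in $D^{\ge j+c+2}$ if $Q[p]=0$. Since $j\ge n$ and the filtration is complete, the lemma follows. ∎

### 4.5. Frobenius dominates in positive weight

Represent $\mathsf M$ and $\mathsf P$ by semi-free complexes of graded $\Lambda$-modules, and represent $\mathrm{can}$ and $\varphi$ by chain maps. Multiplication by powers of $t$ makes the $\mathsf M_w$ an increasing family of subcomplexes of $\mathsf M_\infty=\operatorname{colim}_w\mathsf M_w$. The same holds for $\mathsf P$.

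This colimit is the base change along the map $\Lambda\to\mathbb F_p$ sending every $t^w$ to 1. So Lemma 3.2 gives $\mathsf M_\infty=M_Z(X)$ and $\mathsf P_\infty=P_Z(X)$, compatibly with both maps. We have
$$\mathrm{can}(\mathsf M_w)\subset\mathsf P_w,\qquad\varphi(\mathsf M_w)\subset\mathsf P_{pw}.$$

For $w\ge0$, put
$$S_w=\operatorname{fib}(\varphi-\mathrm{can}:\mathsf M_w\to\mathsf P_{pw}).$$
By (2), the map $s_1$ for the functor $S$ is the map $S_0\to\operatorname{colim}_wS_w$.

Let $\epsilon=p^{-3}$. By Lemma 4.2(ii), $S_0\to S_\epsilon$ is an equivalence.

For $w>0$, the cone of $S_w\to S_{pw}$ is
$$\operatorname{fib}\big(\varphi-\mathrm{can}:\mathsf M_{pw}/\mathsf M_w\to\mathsf P_{p^2w}/\mathsf P_{pw}\big).$$
On this quotient can is zero, because it maps $\mathsf M_{pw}$ into $\mathsf P_{pw}$. The cone is therefore the weight-$pw$ summand of $\Phi/t^{(p-1)w}$. It lies in $D^{\ge e}$ by Lemma 4.3.

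Apply this to $w=\epsilon,\ p\epsilon,\ p^2\epsilon,\dots$ and pass to the colimit. The cone of $S_0\to\operatorname{colim}_wS_w$ lies in $D^{\ge e}$. This proves Proposition 4.1(b), and with it Theorem A. ∎

### 4.6. Two formulas

We return to arbitrary $r$. The maps $s_0$, $s_1$ and $\rho$ are maps of sheaves of modules over $\bigoplus_{m\ge0}T(m)_X$. Hence
$$\mathrm{Gys}(i^*\alpha)=\alpha\cup\mathrm{Gys}(1),\tag{5}$$
also for classes $\alpha$ with supports.

If $Z=V(x_1,\dots,x_c)$, then
$$\mathrm{Gys}(1)=e(x_1)\cdots e(x_c).\tag{6}$$
Indeed, each $y_k$ is an invariant section of an equivariant line bundle on $\tilde D$. So $\prod e(y_k)$ defines a class in $H^{2c}W(c)$, and $s_1$ sends it to $\prod e(x_k)$. On $\bar N$, the $y_k$ extend to sections of $\mathcal O(1)$ with common zero locus $Z$. So the class maps to $\xi^c$ on $\bar N$, and $\rho s_0$ sends it to 1.

## 5. Cycle classes: proof of Theorem B

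For $x\in X^{(a)}$, write $H^q_x$ for the cohomology of $\operatorname{Spec}\mathcal O_{X,x}$ with supports in $x$. Theorem A gives
$$H^q_x(T(n))\cong H^{q-2a}(k(x),T(n-a))\qquad\text{for }q\le n+a.\tag{7}$$
In particular, $H^q_x(T(n))=0$ for $q<\min(2a,n+a+1)$.

**Part 1.** Take a class in the stated range, and a minimal closed subset $Y_1\subset Y$ such that the class lifts to $H^q_{Y_1}$. Suppose $Y_1$ has a generic point $x$. The lift vanishes in $H^q_x$, hence on a neighbourhood $U$ of $x$. It therefore comes from $Y_1\setminus U$, contradicting minimality. So $Y_1$ is empty.

**Part 2.** If $Y_1$ has codimension $\ge a+1$, part 1 gives $H^q_{Y_1}(X,T(a))=0$ for $q\le2a+1$. Taking the colimit of the localization sequences over all such $Y_1\subset Y$ gives
$$H^{2a}_Y(X,T(a))\cong\bigoplus_{x\in Y\cap X^{(a)}}H^{2a}_x(T(a)).$$
By (7), each summand is free of rank one on $\mathrm{cl}(x)=\mathrm{Gys}(1)$. This defines the classes $\mathrm{cl}(V)$. By (6), $\mathrm{cl}(x)=\prod e(x_k)$ for any regular system of parameters at $x$.

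For part 3 we need compatibility with intersection with a principal divisor.

**Lemma 5.1.** Let $V\subset X$ be integral of codimension $a$. Let $g$ be a function on $X$ that is nonzero on $V$. Then
$$e(g)\cup\mathrm{cl}(V)=\mathrm{cl}(\operatorname{div}g|_V)$$
in cohomology with supports in $V\cap V(g)$.

*Proof.* We use induction on $a$. By part 2, we may assume that $X=\operatorname{Spec}A$ is local of dimension $a+1$, with closed point $x$, and that $\dim V=1$.

*Reduction to complete $A$.* By the induction hypothesis and [Ful, Lemma A.2.7], any regular sequence $g_1,\dots,g_a$ on a regular scheme satisfies
$$e(g_1)\cdots e(g_a)=\mathrm{cl}[V(g_1,\dots,g_a)].$$
Apply this to regular parameters at the generic point of $V$. It shows that $\mathrm{cl}(V)$ pulls back to the class of the cycle $[V\times_A\hat A]$, where $\hat A$ is now the completion at $x$. Completion preserves $\mathrm{cl}(x)$ and the length of $\mathcal O_V/g$. So we may assume $A$ is complete.

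*A pushforward.* The normalization $V'$ of $V$ is now finite over $A$. It is the spectrum of a discrete valuation ring, with closed point $x'$. Embed $V'$ in $\mathbb A^m_A$. It is then closed in $(\mathbb P^1_A)^m$.

Let $\pi:(\mathbb P^1_A)^m\to X$ be the projection. Using (I5), let $\pi_*$ take the coefficient of $\xi_1\cdots\xi_m$. This operation respects supports, commutes with localization on $X$, and is linear over the cohomology of $X$.

If $z'\in\mathbb A^m_A$ is closed in its fibre over $z\in X$, then over $\mathcal O_{X,z}$ we have
$$\pi_*\mathrm{cl}(z')=[k(z'):k(z)]\,\mathrm{cl}(z).$$
To see this, factor $\pi$ to reduce to $m=1$. Then $z'$ is cut out by regular parameters at $z$ and a monic polynomial $h$ of degree $d=[k(z'):k(z)]$. Regard $h$ as a section of $\mathcal O(d)$. Then $\mathrm{cl}(z')=\pi^*\mathrm{cl}(z)\cup e(h)$, and $e(h)$ lifts $d\xi$. The formula follows. Applied to the generic point of $V'$, it gives $\pi_*\mathrm{cl}(V')=\mathrm{cl}(V)$.

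*Conclusion.* Since $V'$ is regular, (5) shows that $e(g)\cup\mathrm{cl}(V')=\mathrm{Gys}(e(g|_{V'}))$. Let $\varpi$ be a function near $x'$ lifting a uniformizer of $V'$. By (5) and (6),
$$e(g)\cup\mathrm{cl}(V')=\operatorname{ord}_{V'}(g)\,e(\varpi)\cup\mathrm{cl}(V')=\operatorname{ord}_{V'}(g)\,\mathrm{cl}(x').$$
Applying $\pi_*$ gives
$$e(g)\cup\mathrm{cl}(V)=\operatorname{ord}_{V'}(g)\,[k(x'):k(x)]\,\mathrm{cl}(x)=\operatorname{length}(\mathcal O_V/g)\,\mathrm{cl}(x).\qquad∎$$

**Part 3.** For $x\in X^{(a)}$ and $f\in k(x)^\times$, define
$$\mathrm{cl}(f)=\mathrm{Gys}((f))\in H^{2a+1}_x(T(a+1)).$$
Let $V$ be the closure of $x$, and let $\delta$ be the boundary map to $\bigoplus_{z\in X^{(a+1)}}H^{2a+2}_z$.

Near a given $z\in V\cap X^{(a+1)}$, write $f$ as a quotient of restrictions of functions on $X$. For such a function $g$, formula (5) gives $\mathrm{cl}(g|_V)=(g)\cup\mathrm{cl}(V)$. Its boundary is $\pm e(g)\cup\mathrm{cl}(V)$. So Lemma 5.1 gives
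$$\delta\,\mathrm{cl}(f)=\pm\,\mathrm{cl}(\operatorname{div}f),\tag{8}$$
with a universal sign. Boundaries vanish in $H^{2a+2}(X,T(a+1))$. Hence cl factors through rational equivalence. ∎

## 6. Proof of Theorem C

We write the groups in (1) additively.

### 6.1. The coniveau spectral sequence in weight two

Let $A$ be a regular local ring with fraction field $K$. Consider
$$E_1^{a,b}=\bigoplus_{X^{(a)}}H_x^{a+b}(T(2))\ \Longrightarrow\ H^{a+b}(A,T(2)).$$
By (7), we have $E_1^{a,b}=\bigoplus H^{b-a}(k(x),T(2-a))$ for $b\le2$. In particular
$$E_1^{a,b}=0\qquad\text{if }b\le2\text{ and }a>b.\tag{9}$$

By [MS], and [BK] in characteristic $p$, we have $H^2(K,T(2))=K_2(K)/p^r$. So the row $b=2$ is
$$K_2(K)/p^r\to\bigoplus_{X^{(1)}}k(x)^\times/p^r\to\bigoplus_{X^{(2)}}\mathbb Z/p^r .$$

Up to signs, this is (1) modulo $p^r$. For the second map this is (8). For the first, work over a discrete valuation ring with uniformizer $\varpi$. Then $K_2(K)$ is generated by symbols $\{u,u'\}$ and $\{\varpi,u\}$, with $u,u'$ units. Their boundaries are $0$ and $\pm e(\varpi)\cup(u)=\pm\mathrm{Gys}((\bar u))$, as required.

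By (9), no higher differential leaves $E_2^{0,2}$. Hence
$$\operatorname{im}\big(H^2(A,T(2))\to K_2(K)/p^r\big)=\ker(\partial\bmod p^r).\tag{10}$$

**Lemma 6.1.** Suppose $K$ has characteristic 0, and take $r=1$. The group (10) is generated by symbols $\{u,u'\}$ with $u,u'\in A^\times$.

*Proof.* Let $\theta\in H^2(A,T(2))$. We first lift $\theta$ to a smooth $\mathbb Z$-algebra.

By (I1), $\theta$ comes from a finitely generated subring $A_0\subset A$. Write $A_0$ as a quotient of a finitely generated polynomial ring over $\mathbb Z$, and let $B_0$ be the henselization of that ring along the kernel.

For any ring $B$ there is a fibre sequence [BL, §8.4]
$$R\Gamma(B,j_!\mu_p^{\otimes2})\to T(2)(B)\to T(2)(\hat B),$$
where $j$ is the inclusion of $\operatorname{Spec}B[1/p]$ and $\hat B$ is the $p$-completion. The first term is the same for $B_0$ and $A_0$, by Gabber's affine base change theorem [Ga].

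The map $\hat B_0\to\hat A_0$ is a henselian surjection of $p$-complete rings. For such a map, the fibre on $\mathbb Z/p(i)$ lies in degrees $\le i$ [AMMN, Theorem 5.2]. It follows that $H^2(B_0,T(2))\to H^2(A_0,T(2))$ is surjective.

The ring $B_0$ is a filtered colimit of smooth $\mathbb Z$-algebras. So $\theta$ is the image of a class $\theta_B\in H^2(B,T(2))$ under a map $B\to A$, where $B$ is a local ring of a smooth $\mathbb Z$-scheme.

The Gersten complex for $K_2(B)$ is exact [Q, Bl, GL], and $K_2(B)$ is generated by symbols of units [W, III.5.10.5]. Let $\beta\in K_2(\operatorname{Frac}B)$ represent the generic value of $\theta_B$. By (10) for $B$, we have $\partial\beta=p\alpha$ for some $\alpha$. Since $\operatorname{div}\partial\beta=0$, we get $\operatorname{div}\alpha=0$. So $\alpha=\partial\gamma$ for some $\gamma$, and $\beta-p\gamma\in K_2(B)$.

After subtracting symbols of units of $B$, we may therefore assume that $\theta_B$ is generically zero. Let $\mathfrak q=\ker(B\to K)$. The ring $B_{\mathfrak q}$ is essentially smooth over $\mathbb Q$. By Bloch–Ogus injectivity [BO], $\theta_B$ vanishes on $B_{\mathfrak q}$. Hence it vanishes on $K$. ∎

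### 6.2. Exactness and Chow groups

Parts 1 and 2 of Theorem C are known if $A$ contains a field [Pa]. So assume that $K$ has characteristic 0. Let $\mathcal H=\ker(\operatorname{div})/\operatorname{im}\partial$ be the middle homology of (1).

We use Quillen's spectral sequence [Q, §7.5]
$$\mathsf E_1^{a,b}=\bigoplus_{X^{(a)}}K_{-a-b}(k(x))\ \Longrightarrow\ K_{-a-b}(A).$$
Here $\mathsf E_2^{1,-2}=\mathcal H$ and $\mathsf E_2^{a,-a}=CH^a(A)$. Since $K_0(A)=\mathbb Z$ and $K_1(A)=A^\times$ inject into the $K$-groups of $K$, we have $\mathsf E_\infty^{1,-2}=0$, and $\mathsf E_\infty^{a,-a}=0$ for $a>0$.

**Step 1: $\mathcal H$ is torsion.** No differential $d_s$ with $s\ge2$ enters position $(1,-2)$. The finitely many that leave it land in quotients of the groups $CH^{s+1}(A)$. These groups are torsion, because $CH^a(A)_{\mathbb Q}\cong\operatorname{gr}^aK_0(A)_{\mathbb Q}$ [GS, Theorem 8.2]. Since $\mathsf E^{1,-2}_\infty=0$, the group $\mathcal H$ is torsion.

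**Step 2: every torsion element of $\bigoplus_{X^{(1)}} k(x)^\times$ lies in $\operatorname{im}\partial$.** Let $\mathfrak p$ have height one, and let $\zeta\in k(\mathfrak p)$ be a root of unity. The ring $(A/\mathfrak p)[\zeta]\subset k(\mathfrak p)$ is a finitely generated torsion $A$-module.

Multiplication by $\zeta$ on it defines a class in $K_1(\mathcal M^1)$, where $\mathcal M^1$ is the category of such modules. This class maps to $\zeta$ in $\bigoplus k(x)^\times$. In the localization sequence
$$K_2(K)\to K_1(\mathcal M^1)\to K_1(A)\to K_1(K),$$
the last map is injective. So the class comes from $K_2(K)$, and $\zeta\in\operatorname{im}\partial$.

**Step 3: $\mathcal H$ is torsion-free.** Let $p$ be any prime, and suppose that $p\alpha=\partial\beta$. By (10) and Lemma 6.1, we can write $\beta=\beta_0+p\gamma$, where $\beta_0$ is a sum of symbols of units of $A$. Then $\partial\beta_0=0$, so $p(\alpha-\partial\gamma)=0$. By Step 2, $\alpha\in\operatorname{im}\partial$.

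Steps 1 and 3 give $\mathcal H=0$.

The group $\mathsf E_2^{0,-1}=A^\times$ consists of permanent cycles. From the second page on, the only differential into position $(2,-2)$ comes from this group. The only differentials into position $(3,-3)$ come from this group and from $\mathcal H$. All of them vanish. Therefore
$$CH^2(A)=\mathsf E_\infty^{2,-2}=0,\qquad CH^3(A)=\mathsf E_\infty^{3,-3}=0.$$
This proves parts 1 and 2.

### 6.3. Degree three

Let $A$ again be any regular local ring. By part 1 and right exactness of the tensor product, $E_2^{1,2}=E_2^{2,2}=0$ in the spectral sequence of §6.1. Together with (9), this gives
$$H^3(A,T(2))\cong E_2^{0,3}=\ker\Big(H^3(K,T(2))\to\bigoplus_{X^{(1)}}H^4_x(T(2))\Big).$$
This is part 3. ∎
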